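# Flat tori are not determined by their marked length spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge 53$ we construct a non-flat $C^\infty$ Riemannian metric on $T^n$ with the same marked length spectrum, and hence the same stable norm, as the cubic flat torus. For every $n\ge13$ we construct a $C^\infty$ metric on $T^n$ whose stable norm is not differentiable at some totally irrational vectors. This disproves a conjecture of Mather.

## 1. Introduction

The *marked length spectrum* of a metric on $T^n=\mathbb R^n/\mathbb Z^n$ assigns to $h\in\mathbb Z^n$ the length $\ell(h)$ of a shortest closed curve in the class $h$. Its homogenization $\|h\|=\lim_j\ell(jh)/j$ extends to the *stable norm* on $H_1(T^n;\mathbb R)$. The stable norm is defined in the same way on any closed manifold.

### Rigidity of flat tori

Does the marked length spectrum, or even the stable norm, determine a flat metric among all Riemannian metrics? The best previous results are all positive.

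* Bangert [Ba] proved that the stable norm does so for $n=2$.
* By Burago and Ivanov [BI], the stable norm together with the volume does so for every $n$.
* Marques, Neves and Sun [MNS] proved that the stable norm does so among metrics smoothly close to the flat one. They list the global question for $n>2$ as open, for both invariants.

The non-flat examples in [MNS] and [N] concern areas of hypersurfaces, not lengths.

**Theorem A.** *For every $n\ge53$ there is a non-flat $C^\infty$ metric on $T^n$ with $\ell(h)=|h|$ for all $h\in\mathbb Z^n$.*

We prove the following more general statement.

**Theorem A′.** *Let $M$ be a closed connected oriented manifold of dimension at least $53$. Let $\varphi:\mathbb Z^k\to H_1(M;\mathbb Z)$ be a homomorphism whose image spans $H_1(M;\mathbb R)$. There is a $C^\infty$ metric $g$ on $M$ such that:*

* *each class $\varphi(h)$ contains a closed curve of length at most $|h|$;*
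* *the stable norm is the quotient, under $\varphi$, of the Euclidean norm of $\mathbb R^k$.*

*On a given closed ball, $g$ can be taken to be a constant multiple of any given metric $g_0$.*

Theorem A follows by taking $\varphi=\mathrm{id}$ and $g_0$ non-flat on the ball. If the ball contains a round cap larger than a hemisphere, then $g$ has conjugate points, so its geodesic flow is not $C^0$-integrable. Its Mather function is nevertheless $\beta(h)=|h|^2/2$. Thus regularity of $\beta$ does not imply integrability, which answers a question of Massart and Sorrentino [MS].

### Mather's differentiability conjecture

On $T^2$ the stable norm is differentiable in irrational directions [Ba, Ma1]. Burago, Ivanov and Kleiner [BIK] proved that on $T^n$, at a vector with rationally independent coordinates, it is differentiable in at least one non-radial direction. They also showed that full differentiability can fail for metrics of finite smoothness.

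Mather asked whether, for $C^\infty$ metrics, the stable norm is differentiable at every $h\ne0$ within the smallest rational subspace containing $h$ [Ma2]. He conjectured that the corresponding property holds for all $C^\infty$ Tonelli Lagrangians. See Massart [Ms], who proved it for time-periodic Lagrangians on $T^2$.

**Theorem B.** *For every $n\ge13$ there are an irrational $\theta$, a number $N>0$, and a $C^\infty$ metric on $T^n$ with stable norm*
$$\Big\|x_1(\mathbf e_1+\theta\mathbf e_2)+\sum_{i\ge2}x_i\mathbf e_i\Big\|=N|x_1|+\sum_{i\ge2}|x_i|.$$

This norm is not differentiable at any vector $(1,\theta,x_3,\dots,x_n)$, and almost all such vectors have rationally independent coordinates. So the conjecture is false.

Polytopes with vertices in rational directions were realized as stable balls in [BB, J]. Theorem B gives a vertex in an irrational direction. The positive theorem of [BIK] is paraphrased in [AL] as excluding this, but its hypothesis does not hold at $\mathbf e_1+\theta\mathbf e_2$.

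The bounds $53$ and $13$ are not optimized. We do not treat lower dimensions or real-analytic metrics.

### Method

Our construction resembles the homogenization scheme of Vernicos [V]. There, a macroscopic quadratic form arises as an average over a fast variable, and the error is absorbed by a corrector solving a cell problem. The stable norm is compared with this form through the sup norms of closed $1$-forms. With harmonic correctors the form is the Albanese metric, and equality is a rigid condition.

Here the fast variable is a counter. At each step, a curve may wind once more around the $i$-th circle, at a price set by the counter. The prices are equidistributed, so the total cost is quadratic in the winding numbers. One counter serves all directions, so its memory fits in a bounded number of dimensions.

A curve could try to cheat by moving sideways and altering the memory. We store the memory in a Tower of Hanoi, which makes this too expensive. Finally, four flat directions and Lagrange's four-square theorem produce exact square roots.

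We also use Hedlund's tubes [H], the action potentials of weak KAM theory [F], the affine coding of machines [Mo, CMPP], the three-in-a-row Tower of Hanoi [SGS], and van der Corput's sequence. The idea that high dimension leaves room for a robust aperiodic family of minimizers comes from [BIK].

## 2. From affine systems to metrics

An *affine system* in $\mathbb R^m$ is a finite set $E$ together with, for each $e\in E$, compact boxes $D'_e\subset\operatorname{int}D_e$ and an affine map $F_e$ with positive diagonal linear part.

* An *orbit* is a sequence $(e_t,x_t)_{t\ge0}$ with $x_t\in D'_{e_t}$ and $x_{t+1}=F_{e_t}x_t$.
* A *cycle* is any family $(e_t,x_t)_{t\in\mathbb Z/T}$ with $x_t\in D_{e_t}$. Its *energy* is $\mathcal E=\sum_t|x_{t+1}-F_{e_t}x_t|^2$.

Fix $r\in\{0,4\}$ and vectors $\xi_e\in\{0,1,2\}^r$, and let $B=[-10,10]^r$. A *weighting* assigns to each $e$ a class $h_e\in H_1(M;\mathbb Z)$ and a number $\ell_e>0$. Put
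$$L_e(y,y')=\sqrt{\ell_e^2+|y'+\xi_e-y|^2}.$$
The weighting *$K$-dominates* $p\in H^1(M;\mathbb R)$ if $\langle p,h_e\rangle\ge-\ell_e/4$ for all $e$, and
$$\sum_t\langle p,h_{e_t}\rangle\le\sum_tL_{e_t}(y_t,y_{t+1})+K\mathcal E\tag{1}$$
for every cycle and all $(y_t)\in B^{\mathbb Z/T}$.

**Proposition 1.** *For each $K\ge1$ there is $\ell_*$, depending only on $K$ and the affine system, with the following property. Let $M$ be closed, connected and oriented, of dimension $n\ge m+r+3$, and let $\mathcal P\subset H^1(M;\mathbb R)$ be bounded. Suppose we are given:*

* *finitely many weightings with all $\ell_e\ge\ell_*$, each of which $K$-dominates $p$ or $-p$ for every $p\in\mathcal P$;*
* *finitely many "loops" $(h,\ell)\in H_1(M;\mathbb Z)\times(0,\infty)$ with $|\langle p,h\rangle|\le\ell$ for all $p\in\mathcal P$.*

*Then $M$ has a $C^\infty$ metric with the following properties.*

1. *Every closed curve $\gamma$ has length at least $\langle p,[\gamma]\rangle$, for all $p\in\mathcal P$.*
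2. *For each loop $(h,\ell)$ there is a closed curve of class $h$ and length $\ell$.*
3. *For each weighting, each orbit, and each sequence $y_t\in[-2,2]^r$, the class $\sum_{t=1}^Th_{e_t}$ contains a closed curve of length at most $\sum_{t=1}^TL_{e_t}(y_t,y_{t+1})+O(1)$. The term $O(1)$ is absent if $(e_t,x_t,y_t)$ is $T$-periodic.*
4. *On a given closed ball, the metric is a constant multiple of a given metric $g_0$.*

**Proof.** *Step 1: tubes.* Add coordinates $\zeta=(\zeta_1,\zeta_2,\zeta')\in\mathbb R^{n-1-m-r}$. Choose increasing affine maps $\iota_e$ sending $[-2,2]$ onto pairwise disjoint subintervals of $(-1,1)$. Put
$$\hat D_e=D_e\times B\times\iota_e[-2,2]\times[-2,2]^{n-2-m-r},$$
$$\hat F_e(x,y,\zeta)=(F_ex,\ y-\xi_e,\ \iota_e^{-1}\zeta_1,\ \iota_e\zeta_2,\ \zeta').$$
The boxes $\hat D_e$ are pairwise disjoint, and so are their images.

For each weighting choose a coordinate ball in $M$, with coordinates $(t,x,y,\zeta)$. Call the disc $t=0$ its *hub*; we take it large enough to contain all these boxes. For each $e$, attach a *tube* $[0,1]\times\hat D_e$. Near $s=0$ its point $(s,z)$ is the point $(\ell_es,z)$ of the ball, and near $s=1$ it is $(\ell_e(s-1),\hat F_ez)$. The core of the tube, closed up in the hub, is to have class $h_e$.

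The tubes can be chosen smooth, embedded and disjoint, except for the prescribed overlaps of their ends in the hub. Indeed, they are $1$-handles attached to the ball along disjoint discs. Their cores can be made disjoint because $n\ge3$, and the framings can be matched because $M$ is oriented and $\hat F_e$ preserves orientation.

For each loop choose a solid torus $(\mathbb R/\ell\mathbb Z)\times(\text{disc})$ of class $h$, with first coordinate $t$. Keep the pieces belonging to different weightings and loops disjoint from each other and from the given ball. Let $Z$ be the union of all tubes and solid tori, and let $O$ be its interior.

The gluing maps are products, and are translations in $t$ and $y$. Hence $dt=\ell_e\,ds$, $\partial_t$, $dy_i$ and $\partial_{y_i}$ are smooth on $O$. On the solid tori we omit all terms involving $y$.

Consider an orbit and a sequence $y_t$ as in (3). Since the $\iota_e$ are contractions, we can choose the $\zeta$-coordinates in $[-1,1]$ compatibly with all the maps $\hat F_{e_t}$, and periodically if the orbit is periodic. In the tube $e_t$, keep $x$ and $\zeta$ constant, and let $y$ move linearly from $y_t$ to $y_{t+1}+\xi_{e_t}$. For $t\ge1$ these segments join to form a curve. All such curves stay a definite distance from the side walls of the tubes they traverse, so they lie in one compact subset of $O$.

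Choose $\rho\in C_c^\infty(O)$, with $0\le\rho\le1$, equal to $1$ on this compact set and on the cores of the solid tori. Define $g$ by its dual quadratic form:
$$g^*(\eta)=\rho\Big(\eta(\partial_t)^2+\sum_i\eta(\partial_{y_i})^2+\varepsilon|\eta^\perp|_{g_0}^2\Big)+(1-\rho)\,\varepsilon|\eta|_{g_0}^2,\tag{2}$$
where $\eta^\perp=\eta-\eta(\partial_t)dt-\sum_i\eta(\partial_{y_i})dy_i$. This form is smooth and positive definite. Where $\rho=1$, the vectors $\partial_t,\partial_{y_i}$ are orthonormal. Properties 2–4 follow, on closing up non-periodic curves inside the hub. It remains to prove property 1 for small $\varepsilon$.

*Step 2: a potential on the hub.* Fix a weighting that $K$-dominates $p$. Let $Q$ be a cube containing all $D_e$ and $F_eD_e$. For $(x,y)\in Q\times[-12,12]^r$ define
$$U(x,y)=\inf\sum_{t=0}^{T-1}\Big(L_{e_t}(y_t,y_{t+1})+K|x_{t+1}-F_{e_t}x_t|^2-\langle p,h_{e_t}\rangle\Big).$$
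The infimum is over all $T\ge1$ and all chains with $(x_t,y_t)\in D_{e_t}\times B$ for $t<T$ and $(x_T,y_T)=(x,y)$.

Each sum is Lipschitz in $x$ with constant $C_0=2K\operatorname{diam}Q$. If $\ell_*\ge192$, it is Lipschitz in $y$ with constant $1/4$. Moving the endpoint to $(x_0,y_0)$ makes the sum nonnegative, by (1). So $U$ is finite, has the same Lipschitz constants, and has oscillation at most $C_0\operatorname{diam}Q+12$. Take $\ell_*$ so large that also $\ell_*/4$ exceeds this bound and $\ell_*\ge2C_0^2$.

By definition, for $(x,y)\in D_e\times B$,
$$U(x',y')+\langle p,h_e\rangle\le U(x,y)+L_e(y,y')+K|x'-F_ex|^2.\tag{3}$$

*Step 3: interpolation along a tube.* Let $K_1=K\max_e\max(1,\|dF_e\|^2)$. On $[0,1]\times D_e\times B$ set
$$G(s,x,y)=\min_{(x',y')\in D_e\times B}\Big(U(x',y')+\sqrt{s^2\ell_e^2+|y-y'|^2}+\frac{K_1|x-x'|^2}{s}\Big),$$
$$R(s,x,y)=U(F_ex,y-\xi_e)+\langle p,h_e\rangle+(1-s)\ell_e/2,$$
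with $G(0,\cdot)=U$. Let $f_e=\min(G,R)$. The oscillation bound gives $R\ge G$ at $s=0$, and (3) gives $G\ge R$ at $s=1$. Thus
$$f_e(0,x,y)=U(x,y),\qquad f_e(1,x,y)=U(F_ex,y-\xi_e)+\langle p,h_e\rangle.\tag{4}$$

Compare a minimizer $(x',y')$ in the definition of $G$ with $(x,y')$ and with $(x',y)$. This gives
$$|x-x'|\le C_0s/K_1,\qquad |y-y'|\le\tfrac8{15}s\ell_e.$$
Put $a=K_1|x-x'|^2/s^2$ and $\tan\phi=|y-y'|/(s\ell_e)$. Then $a\le\ell_e/2$ and $\cos\phi\ge3/4$. At interior points of differentiability,
$$\partial_sG=\ell_e\cos\phi-a,\qquad|\nabla_yG|=\sin\phi,\qquad|\nabla_xG|^2=4K_1a.$$
Hence $G$ is Lipschitz up to $s=0$, and $\ell_e^{-2}(\partial_sG)^2+|\nabla_yG|^2\le1-a/\ell_e$. For $R$, the same expression is at most $\frac14+\frac1{16}$. Consequently there is $\varepsilon_0>0$, independent of $p$, such that
$$\ell_e^{-2}(\partial_sf_e)^2+|\nabla_yf_e|^2+\varepsilon_0|\nabla_xf_e|^2\le1\quad\text{a.e.}\tag{5}$$

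*Step 4: a global closed form.* Choose smooth closed representatives $\Omega_p$, linear in $p$ and vanishing near the hubs. On a tube, $\Omega_p$ has a primitive equal to $0$ at $s=0$ and to $\langle p,h_e\rangle$ at $s=1$. Subtract this primitive from $f_e$. By (4), the differences agree on the hub. For a weighting that dominates $-p$, do this for $-p$ and change the sign. On a solid torus, take a primitive of $\langle p,h\rangle\,dt/\ell-\Omega_p$.

We obtain a function on $Z$ that is Lipschitz, because the tubes are products near the hubs. After normalizing the additive constants, its Lipschitz constant is bounded uniformly over $p\in\mathcal P$. Extend it to a function $u_p$ on $M$ with the same Lipschitz constant.

By (2) and (5), we have $g^*(\Omega_p+du_p)\le1$ a.e. for all $p\in\mathcal P$, once $\varepsilon$ is small. Smoothing $u_p$ gives smooth closed forms of class $p$ and norm at most $1+o(1)$. Integrating them over $\gamma$ proves property 1. ∎

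## 3. Tower automata

A *tower automaton* has a finite set $A$ of labels. A *configuration* is a nonempty finite or infinite sequence of labels, placed in cells $1,2,\dots$. There are three finite sets of rewriting rules, not necessarily deterministic:

* *pair rules* rewrite two adjacent cells;
* *end rules* rewrite the last cell of a finite configuration;
* *input rules* rewrite cell 1, and may carry extra data.

A *round* consists of finitely many applications of pair and end rules, followed by one input rule. A *run* is a sequence of successive rounds.

Fix $0<\kappa<1$. For distinct configurations, put $\operatorname{dist}(\omega,\omega')=\kappa^j$, where $j$ is the length of their longest common initial segment.

A *schedule* lists, for each round, a finite sequence of cells that are *offered*. When $j$ is offered, one may apply a pair rule to $(j,j+1)$, or an end rule if $j$ is last. The schedule is *fair* if each cell $j$ is offered at least once in every $3^{j-1}$ consecutive rounds.

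**Proposition 2.** *Let $m_0\ge1$, and let $\lambda\ge12$ be a multiple of $3$ with*
$$(\lambda/3)^{m_0}\ge2|A|,\qquad 27\lambda^2\kappa<1.$$
*There are an affine system in $\mathbb R^{3m_0+1}$, an input rule attached to each $e\in E$, and a constant $K_0$, with the following properties.*

**(a)** *For every cycle there are configurations $\omega_t,\omega'_t$ $(t\in\mathbb Z/T)$ such that $\omega'_t$ arises from $\omega_t$ by a round with the input rule of $e_t$, and*
$$\sum_t\operatorname{dist}(\omega'_t,\omega_{t+1})\le K_0\mathcal E.$$

**(b)** *For each $1\le J\le\infty$ there is a fair schedule on $J$ cells such that every run following it is realized by an orbit with the same input rules. If $J<\infty$, the schedule has period $3^J$. If moreover the run is eventually $T$-periodic and $3^J\mid T$, then so is the orbit.*

**Proof.** *Step 1: states.* A *token* is a label together with a bit, marked or unmarked. A *state* consists of four infinite stacks. Three of them, the *pegs* $0,1,2$, hold tokens. The fourth, the *control stack* $\pi_1\pi_2\dots$, holds letters from $\{0,1,2,*\}$, with $\pi_1\ne*$.

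A state is decoded by repeating the following procedure. If the top control letter is $*$, stop. Otherwise remove the top token of the peg named by that letter and call it the next *disc*. If this token is marked, also remove the control letter.

This gives discs $1,2,\dots$, each with a label and a peg, and each *governed* by a control letter. The labels form a configuration. Tokens that are never reached are *spare*.

*Step 2: moves.* A move has type $\{P,P'\}=\{0,1\}$ or $\{1,2\}$. Let $P''$ be the third peg. The move is impossible if $\pi_1=\pi_2=P''$. Otherwise let $i\in\{1,2\}$ be least with $\pi_i\ne P''$. If $\pi_i=*$, nothing happens. If not, name the pegs so that $\pi_i=P$, and proceed as follows.

1. If the top token of $P$ is unmarked, mark it and duplicate $\pi_i$.
2. Carry this token to the top of $P'$, and replace $\pi_i$ by $P'$.
3. If $\pi_{i+1}=P'$, unmark the token and delete $\pi_i$.
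4. Optionally apply a rule. If the token is unmarked, this is a pair rule on it and the token beneath it. If it is marked and $\pi_{i+1}=*$, this is an end rule on it.

Operations 1 and 3 do not change the decoding. So the move transfers the smallest disc on $P\cup P'$ to the other of these two pegs, and operation 4 applies a legitimate rule to the configuration. If there is no disc on $P\cup P'$, the decoding is unchanged. In that case either $\pi_i=*$, or $\pi_1$ governs infinitely many discs and only spare tokens are touched.

On the positions $\{0,1,2\}^j$ of the first $j$ discs, the two types of move generate a path from $0^j$ to $2^j$ through all positions, with a loop at each end. This follows by induction on $j$. The graph for $j+1$ consists of three copies of the graph for $j$, with copies $0,1$ joined at $2^j$ and copies $1,2$ joined at $0^j$. Therefore:

> **(H)** When the two types alternate, any $2\cdot3^j$ consecutive moves traverse each edge of this path in both directions. Exactly two of them move none of the first $j$ discs.

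A round of the stack machine consists of 18 alternating moves, starting with type $\{0,1\}$, followed by an input rule on the top token of peg $\pi_1$. A move inspects at most the three top entries of each stack, and lowers each stack by at most one. So a round involves only the top 21 entries of each stack.

An *instruction* $e$ specifies these four words of length 21 and the choices made in one possible round. It replaces the four words by new words. Let $E$ be the finite set of instructions. A word in $E$ is *executable* if some state can perform it.

*Step 3: two properties of executable words.*

**(i)** *During an executable word of length at most $3^j$, the height of each stack changes by at most $j+18$.*

If there are at least $j$ discs, (H) shows that at most $j+18$ distinct tokens are moved. If there are fewer, only discs are moved. This bounds the changes of the pegs. The change in height of the control stack equals the change in the number of marks, and marks change only on moved tokens.

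**(ii)** *If two states perform the same word of length $3^j$, their initial configurations are at distance at most $\kappa^j$.*

Number the positions in each stack once and for all, so that changes at the top do not renumber lower positions. The word determines the initial contents of each stack down to the deepest position that it ever specifies.

Let the first state have $J$ discs. By (H), each of its first $\min(j,J)$ discs is moved, so its initial position is reached.

Put $j'=\min(j,J+1)$. If $j'=J+1$, regard the terminal $*$ as governing disc $j'$. Consider the first move that moves none of the discs $1,\dots,j'-1$. Until then, the letter governing disc $j'$ keeps its position. Indeed, its depth is one plus the number of marked smaller discs, and this number changes exactly as the control height does. Just before that move, all smaller discs lie on $P''$. They are all governed by $\pi_1$, since $\pi_1=\pi_2=P''$ is excluded. So disc $j'$ is governed by $\pi_1$ or $\pi_2$, and the position of its letter is reached.

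The word therefore determines everything used to decode the first $j$ discs, or the whole configuration if $J<j$. This proves (ii).

*Step 4: affine coding.* Divide $[-1,1]^{m_0}$ into $(\lambda/3)^{m_0}$ equal cubes, and assign distinct cubes to the possible tokens. For a token $a$, let $f_a(x)=x/\lambda+(\text{centre of its cube})$. The sets $f_a([-2,2]^{m_0})$ are pairwise disjoint subsets of $(-1,1)^{m_0}$. Do the same in dimension one for the four control letters.

For a word $w$, let $f_w$ be the corresponding composition. For a quadruple of words, let $f_w$ be the product map on $\mathbb R^m$, where $m=3m_0+1$. If the instruction $e$ replaces $w$ by $w'$, put
$$F_e=f_{w'}f_w^{-1},\quad D'_e=f_w[-1,1]^m,\quad D_e=f_w[-\tfrac32,\tfrac32]^m,\quad D_e^+=f_w[-2,2]^m.$$
Each state determines a point, by intersecting nested cubes. Each run of the stack machine then gives an orbit.

Conversely, suppose $\tilde x_t\in D^+_{e_t}$ and $\tilde x_{t+1}=F_{e_t}\tilde x_t$ along a finite word. Then the word is executable. To see this, assign to each stack coordinate its *address*: the maximal finite or infinite word whose prefixes $w$ all have that coordinate in $f_w([-2,2]\times\dots\times[-2,2])$. On $D_e^+$, the map $F_e$ acts on addresses exactly as $e$ acts on stacks. Finite addresses can be completed by arbitrary fixed tails.

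*Step 5: proof of (a).* Extend the cycle periodically, and put
$$\delta_t=|x_{t+1}-F_{e_t}x_t|,\qquad\varepsilon_j=\tfrac12\,3^{-j}\lambda^{-j-39}.$$

**(iii)** *If $\delta_t,\dots,\delta_{t+3^j-1}\le\varepsilon_j$, then $e_t\cdots e_{t+3^j}$ is executable.*

Set $\tilde x_t=x_t$ and $\tilde x_{s+1}=F_{e_s}\tilde x_s$. Let $s\le t+3^j$, and suppose that $\tilde x_i\in D^+_{e_i}$ for $t\le i<s$. Then $e_t\cdots e_{s-1}$ is executable. By (i), the composition along any of its subwords has linear part of norm at most $\lambda^{j+18}$. Hence
$$|x_s-\tilde x_s|\le3^j\lambda^{j+18}\varepsilon_j=\tfrac12\lambda^{-21},$$
so $\tilde x_s\in D^+_{e_s}$. Induction proves (iii).

For each $t\in\mathbb Z/T$, choose a state that performs the longest possible initial segment of $e_te_{t+1}\cdots$. Call its length $n_t\in[1,\infty]$. If $n_t=\infty$, such a state exists by compactness. Let $\omega_t$ and $\omega_t'$ be its configurations before and after $e_t$.

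Since $n_{t+1}\ge n_t-1$, the states underlying $\omega'_t$ and $\omega_{t+1}$ perform a common word of length $n_t-1$. If $n_t=\infty$, then $\omega'_t=\omega_{t+1}$ by (ii). Otherwise let $j\ge1$ be least with $n_t\le3^j$. Then $\operatorname{dist}(\omega'_t,\omega_{t+1})\le\kappa^{j-1}$ by (ii), and $\delta_{t+i}>\varepsilon_j$ for some $0\le i<3^j$ by (iii). In all cases,
$$\operatorname{dist}(\omega'_t,\omega_{t+1})\le\sum_{j\ge1}\kappa^{j-1}\varepsilon_j^{-2}\sum_{0\le i<3^j}\delta_{t+i}^2.$$
Summing over $t$ proves (a), with $K_0=\sum_j\kappa^{j-1}3^j\varepsilon_j^{-2}$. This series converges because $27\lambda^2\kappa<1$.

*Step 6: proof of (b).* Start from a state with $J$ discs in which consecutive control letters before $*$ are distinct. Moves preserve this property, so they are always possible. In such states, a disc $j<J$ is unmarked exactly when it lies on disc $j+1$.

Offer $j$ whenever disc $j$ lands on disc $j+1$, and offer $J$ whenever disc $J$ moves. By (H), cell $j$ is offered in every $2\cdot3^{j+1}=18\cdot3^{j-1}$ consecutive moves. So the schedule is fair. For finite $J$, the positions have period $2\cdot3^J$ moves. Along the run, the state is determined by the positions and labels of the discs. This gives the periodicity statements. ∎

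Both of our automata pass messages. An empty cell absorbs messages until it is *full*. A full cell sends one message onward and becomes empty again. Each input is a message to cell 1.

**Lemma 3.** *Suppose that all cells start empty, that it takes at least four messages to fill a cell, and that a full cell sends at its first offer. Under a fair schedule, no message ever arrives at a full cell.*

**Proof.** Define the *origin* of an input to be its round. Define the origin of any other message to be that of the message that filled its sender. Consider the run up to a first collision.

Successive messages into cell $j$ have origins at least $4^{j-1}$ apart. A message leaves cell $j$ at most $1+3+\dots+3^{j-1}\le4^{j-1}$ rounds after its origin. Since inputs occur at the ends of rounds, cell $j$ is emptied before its next message arrives. So there is no collision. ∎

## 4. Proof of Theorem B

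Let $b\ge5$ be an integer, and let $\theta\in(0,1)$ solve $\theta^2=b\theta-1$. Then $\theta$ is irrational, and $\theta\le\kappa:=2/b$.

The labels are $0,\dots,b-1$, together with two full labels $\bar0,\bar1$. The empty label is $0$. Messages are bits $\nu$.

* Receiving $0$ changes $d$ to $d+1$, for $d<b-1$.
* Receiving $1$ changes $b-1$ to $\bar0$, or $b-2$ to $\bar1$.

No other receptions are allowed. In a pair rule, a cell labelled $\bar\nu$ sends $\nu$ to the next cell and becomes $0$. In an input rule, cell 1 receives a bit. There are no end rules.

Put $\operatorname{val}(d)=d\theta$ and $\operatorname{val}(\bar\nu)=\theta(\theta-\nu)$. Since $\theta^2=b\theta-1$, receiving $\nu$ always increases the value by $\theta-\nu$. So
$$u(\omega)=\sum_j\theta^{j-1}\operatorname{val}(\omega_j)$$
is unchanged by pair rules, and increases by $\theta-\nu$ under an input $\nu$. It is bounded and Lipschitz.

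As $|A|=b+2$, Proposition 2 applies with $m_0=3$ and $\lambda=O(b^{1/3})$, once $b$ is large. This gives an affine system in $\mathbb R^{10}$. By (a), there is $K\ge1$ such that every cycle satisfies
$$\Big|\sum_t(\theta-\nu_{e_t})\Big|=\Big|\sum_t\big(u(\omega_t')-u(\omega_{t+1})\big)\Big|\le K\mathcal E.$$

Apply Proposition 1 with $r=0$ and the following data:

* the single weighting $h_e=\mathbf e_1+\nu_e\mathbf e_2$, $\ell_e=N$, where $N\ge\max(\ell_*,4)$;
* the loops $(\mathbf e_i,1)$ for $i\ge2$;
* the set $\mathcal P=\{p:|p_1+\theta p_2|\le N,\ |p_i|\le1\text{ for }i\ge2\}$.

We have $\langle p,h_e\rangle=p_1+\theta p_2+p_2(\nu_e-\theta)$. So the weighting $K$-dominates every $p\in\mathcal P$ with $p_1+\theta p_2\ge0$. Property 1 shows that the stable norm is at least the norm in Theorem B.

For the reverse inequality, feed an infinite empty configuration with the fixed point of the substitution $0\mapsto0^{b-1}1$, $1\mapsto0^{b-2}1$. Each cell sends on this same sequence. Lemma 3 and Proposition 2(b) therefore give an orbit. Since $u$ is bounded,
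$$\sum_{t=1}^Th_{e_t}=T(\mathbf e_1+\theta\mathbf e_2)+O(1).$$
Property 3 gives $\|\mathbf e_1+\theta\mathbf e_2\|\le N$, and property 2 gives $\|\mathbf e_i\|\le1$ for $i\ge2$. The triangle inequality finishes the proof. ∎

## 5. An automaton with quadratic cost

Fix $k$. Let $b\ge8k+31$ be a power of $3$, and put $\kappa=2/b$.

### Labels and rules

A label is a tuple $(w,d,\sigma,\tau,a)$ with
$$w\in\{0,\dots,b-1\}^4,\qquad d\in\{0,\dots,b\},\qquad\sigma\in\mathbb Z,\quad|\sigma|\le2kb,$$
$$\tau\in\mathbb Z^4+\frac{2dw}b,\quad|\tau|_\infty\le6,\qquad a\in\mathbb Z+\frac{d|w|^2}b,\quad-b\le a\le2b.$$
It is full if $d=b$. A cell that is not full *receives* a message $(\nu,\mu)\in\mathbb Z\times\mathbb Z^4$ *with carry* $z\in\mathbb Z$ by changing its label to
$$\Big(w,\ d+1,\ \sigma+\nu,\ \tau+\mu+\frac{2w}b,\ a+4\nu d+\mu\cdot w+\frac{|w|^2}b-bz\Big).$$
The following rules are allowed whenever all labels stay within their bounds.

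* **Pair rule.** A full cell $(w,b,\sigma,\tau,a)$ becomes $(w,0,0,0,a+z)$, and the next cell receives $(\sigma,\tau)$ with carry $z$.
* **End rule.** A full last cell becomes $(w,0,0,0,a+\sigma)$.
* **Input rule.** Choose $\alpha,\beta\in\{0,1\}^k$, $\xi\in\{0,1,2\}^4$ and $z$. Cell 1 receives $\big(\sum_i(\alpha_i-\beta_i),\,-2\xi\big)$ with carry $z$.

To an input rule we attach $\xi$, the vector $s=\alpha+\beta$, and the *payment* $Y=z+4\sum_i\beta_i$.

There are $O_k(b^7)$ labels. So Proposition 2 applies with $m_0=15$ and $\lambda=O_k(b^{7/15})$, once $b$ is large. Fix such a $b$. We obtain an affine system in $\mathbb R^{46}$, **whatever the value of $k$**. From now on, constants depend only on $k$ and $b$.

### The debt

For $t\in\mathbb Z/b^J$ with base-$b$ expansion $t=\sum_{i=1}^Jt^{(i)}b^{i-1}$, put
$$c^J(t)=\sum_{i=1}^Jt^{(i)}b^{-i}+\tfrac14b^{-J}.$$
For a configuration with $J<\infty$ cells, and for $0\le j\le J$, define
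$$t_j=\sum_{i>j}d_ib^{i-j-1}\in\mathbb Z/b^{J-j},\qquad c_j=c^{J-j}(t_j),\qquad v_j=\sum_{i>j}w_ib^{j-i}.$$
We call $t_0$ the *clock*, and write $c=c_0$ and $v=v_0$. The *debt* is
$$\Gamma=\sum_{j=1}^Jb^{-j}\Big(a_j+4\sigma_jc_j+\tau_j\cdot v_j+\frac{d_j}b|v_j|^2\Big).$$
The *price* of an input is
$$\Pi=\sum_i\big(4c\,\alpha_i+4(1-c)\beta_i\big),$$
with $c$ evaluated before the input. Thus, in each of the $k$ coordinates, two items are on sale, at prices $4c$ and $4(1-c)$.

**Lemma 4.** *The functions $\Gamma$ and $v$ are bounded and Lipschitz, and no rule changes $v$. Pair and end rules preserve $t_0$ and $\Gamma$. An input increases $t_0$ by $1$, and changes $\Gamma$ by*
$$\Delta\Gamma=\Pi+|v|^2-2v\cdot\xi-Y.\tag{6}$$

**Proof.** Suppose two configurations share their first $j$ cells. For $i\le j$, their values of $c_i$ and $v_i$ differ by $O(b^{i-j})$. So their debts differ by $O((j+1)b^{-j})=O(\kappa^j)$.

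We have $v_{j-1}=(w_j+v_j)/b$. If $d_j<b$, we also have $c_{j-1}=(d_j+c_j)/b$. Hence receiving $(\nu,\mu)$ with carry $z$ increases the $j$-th term of $\Gamma$ by
$$b^{-(j-1)}\big(4\nu c_{j-1}+\mu\cdot v_{j-1}+|v_{j-1}|^2-z\big).$$
For $j=1$ this gives (6). For a pair rule on $(j-1,j)$, it is exactly the decrease of the $(j-1)$-st term. The other terms are unchanged, because all $t_i$ with $i\ne j-1$ are unchanged.

The end rule preserves every $t_i$. It preserves $\Gamma$ because $c_J=1/4$ and $v_J=0$. ∎

### The cell problem

For $q\in[0,2]$ and $0\le t<b^J$, put
$$\psi_q(c)=(2q-4c)_++(2q-4(1-c))_+-q^2,\qquad\chi_q^J(t)=\sum_{0\le i<t}\psi_q(c^J(i)).$$
The function $\chi^J_q$ is our corrector.

A *block* is an interval of integers $[il,(i+1)l)$, where $l\le b^J$ is a power of $b$. On a block, $c^J$ runs through a grid $\{(i+\gamma)/l:0\le i<l\}$ with $0<\gamma<1$. If $l=b^J$, then $\gamma=1/4$.

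In one coordinate, the $2l$ prices on a block are $4(i+\gamma)/l$ and $4(i+1-\gamma)/l$, for $0\le i<l$. The $S$ cheapest of them sum to
$$\frac{S^2+\epsilon_S}{l},\qquad\epsilon_S=\begin{cases}0,&S\text{ even},\\4\min(\gamma,1-\gamma)-1,&S\text{ odd}.\end{cases}\tag{7}$$
In particular $|\epsilon_S|\le1$, and all $\epsilon_S$ vanish when $l=b^J$.

**Lemma 5.** *For all $t\in\mathbb Z/b^J$,*
$$\psi_q(c^J(t))\le\chi^J_q(t+1)-\chi_q^J(t).$$
*The functions $\chi^J_q$ are uniformly bounded. If $J,J'\ge j$ and $t\equiv t'\pmod{b^j}$, then*
$$|\chi_q^J(t)-\chi_{q'}^{J'}(t')|\le C(j+1)\big(b^{-j}+|q-q'|\big).$$

**Proof.** By (7), the sum of $\psi_q\circ c^J$ over a block of length $l$ equals
$$\max_{0\le S\le2l}\Big(2qS-\frac{S^2+\epsilon_S}l\Big)-lq^2=-\frac1l\min_{0\le S\le2l}\big((S-lq)^2+\epsilon_S\big).$$
Its absolute value is at most $1/l$. It is $4$-Lipschitz in the offset $\gamma/l$. It is $3$-Lipschitz in $q$, since a minimizing $S$ has $(S-lq)^2\le2$. It is nonpositive when $l=b^J$.

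The last fact proves the first assertion at $t=b^J-1$. For other $t$, that assertion is an equality.

Write $t=b^ji+t''$ with $0\le t''<b^j$. The interval $[0,b^ji)$ is a union of blocks of length at least $b^j$, with fewer than $b$ blocks of each length. It therefore contributes $O(b^{-j})$ to $\chi^J_q(t)$. Taking $j=0$ gives boundedness.

The remaining interval is a union of at most $bj$ blocks. The corresponding blocks for $t'$ have the same lengths, and their offsets differ by at most $b^{-j}$. The Lipschitz bounds finish the proof. ∎

## 6. Proof of Theorem A′

Identify $p\in H^1(M;\mathbb R)$ with $(\langle p,\varphi(\mathbf e_i)\rangle)_i\in\mathbb R^k$, and let $\mathcal P=\{p:|p|=1\}$. We apply Proposition 1 to the system of Section 5, with $r=4$. The required dimension is $46+4+3=53$.

Let $N_0$ be a large integer. Take one weighting for each pair $(H,N)$ with
$$H\in\mathbb Z^k,\qquad N^2\in\mathbb Z,\qquad N_0\le N\le bN_0,\qquad\big||H|-N\big|\le\sqrt k+1,$$
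namely
$$h_e=\varphi(H+s_e),\qquad\ell_e=\frac{N^2+|H|^2+2H\cdot s_e+Y_e}{2N}=N+O(1).\tag{8}$$
Also take a loop $(\varphi(h),|h|)$ for each $h\in\mathbb Z^k$ with $0<|h|<bN_0$. Both families are finite.

### The lower bound

Fix $(H,N)$ and $p\in\mathcal P$. For a finite configuration $\omega$, put
$$\Lambda=\sqrt{N^2+|v|^2},\qquad q=\Lambda p-H.$$
Let $\bar q$ be the nearest point to $q$ in $[0,2]^k$. No rule changes these quantities. For $y\in B$, define
$$W(\omega,y)=\frac1{2\Lambda}\Big(\Gamma+\sum_{i=1}^k\chi^J_{\bar q_i}(t_0)-2v\cdot y\Big).$$

If two configurations share $j$ cells, their values of $v$, $\Lambda$ and $\bar q$ differ by $O(b^{-j})$. So, by Lemmas 4 and 5, $W$ is Lipschitz in $\omega$, with a constant $C_1$ independent of $H$, $N$, $p$ and $y$.

For an input we have $s\in[0,2]^k$, and hence
$$2q\cdot s-|q|^2-\Pi\ \le\ 2\bar q\cdot s-|\bar q|^2-\Pi\ \le\ \sum_i\psi_{\bar q_i}(c).$$
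Substituting (6) and (8) shows that the left side equals
$$2\Lambda\,p\cdot(H+s)-2N\ell_e-2v\cdot\xi-\Delta\Gamma.$$
By the Cauchy–Schwarz inequality,
$$N\ell_e+v\cdot(y'+\xi-y)\le\Lambda L_e(y,y').$$
Combining these facts with Lemma 5, every round $\omega\to\omega'$ with the input rule of $e$ satisfies
$$\langle p,h_e\rangle-L_e(y,y')\le W(\omega',y')-W(\omega,y).\tag{9}$$
The function $W$ extends by continuity to infinite configurations. Inequality (9) persists, as one sees by applying the same round to long truncations.

Sum (9) along a cycle and use Proposition 2(a). This gives (1) with $K=\max(1,C_1K_0)$, which does not depend on $N_0$. If $p\cdot H\ge0$, then also $\langle p,h_e\rangle\ge-2\sqrt k$. So, for large $N_0$, all $\ell_e\ge\ell_*$, and each weighting $K$-dominates $p$ or $-p$.

Proposition 1 now gives a smooth metric whose stable norm is at least the quotient Euclidean norm. To finish the proof, it suffices to find a closed curve of class $\varphi(h)$ and length at most $|h|$ for every $h\in\mathbb Z^k$. The loops provide these curves when $0<|h|<bN_0$.

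### A closed curve in every class

Let $|h|\ge bN_0$. Choose $J\ge1$ such that $T=b^J$ satisfies $N_0\le|h|/T<bN_0$. Write
$$h=TH+S,\qquad S\in\{0,\dots,T-1\}^k,\qquad N^2=\lfloor|h|^2/T^2\rfloor.$$
Then $(H,N)$ is one of our weightings. By Lagrange's four-square theorem,
$$|h|^2=T^2N^2+|X|^2\quad\text{for some }X\in\{0,\dots,T-1\}^4.\tag{10}$$
Put $v=X/T$, $q=S/T$ and $\Lambda=|h|/T$. Then $\Lambda^2=N^2+|v|^2=|H+q|^2$.

Start with the $J$ cells $(w_j,0,0,0,0)$, where $v=\sum_jw_jb^{-j}$. Follow the schedule of Proposition 2(b), letting full cells send at their first offer. At each reception, choose the carry so that the receiver's $a$ lies in $[0,b)$.

*The inputs.* In round $t=0,1,\dots$ the clock reads $t\bmod T$. In coordinate $i$, buy exactly the items priced below $2q_i$. This defines $\alpha$ and $\beta$, and hence $s_t$ and $\Pi_t$. Over a period, the prices in one coordinate are $1/T,3/T,\dots,(4T-1)/T$. So
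$$\sum_{t<T}s_t=S,\qquad\sum_{t<T}\Pi_t=|S|^2/T.\tag{11}$$
On a block of length $l$, each sum $\sum\alpha_i$ and $\sum\beta_i$ is within $1$ of $lq_i/2$. Thus $\sum s_t=lq+O(1)$ on the block, and $\sum\Pi_t=l|q|^2+O(1)$ by (7).

Define, with floors taken coordinatewise,
$$\vartheta_t=\sum_{i<t}\frac{\Lambda^2+|H|^2+2H\cdot s_i+\Pi_i}{2\Lambda^2},\qquad X_t=\lfloor\vartheta_tv\rfloor,\qquad\xi_t=X_{t+1}-X_t.$$
By (11), $\vartheta_{t+T}=\vartheta_t+T$, and hence $X_{t+T}=X_t+X$. Over a block of length $l$, the sequence $\vartheta$ increases by $l+O(1/N_0)$. Take $N_0$ so large that this error is at most $1/b$. Then $\xi_t\in\{0,1,2\}^4$, and
$$\Big|\sum(\xi_t-v)\Big|_\infty\le2\tag{12}$$
over any interval that is a union of at most $b$ blocks.

*The run is legal.* By Lemma 3, no message arrives at a full cell. Suppose that cell $j$ has received $d$ messages since it was last empty. These account for $d$ consecutive blocks of length $b^{j-1}$. By induction on $j$, summing over those rounds gives
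$$\sigma_j=\sum_t\sum_i(\alpha_i-\beta_i),\qquad\tau_j=-2\sum_t(\xi_t-v)-\frac{2d}bv_j.$$
Hence $|\sigma_j|\le2kb$, and $|\tau_j|_\infty\le6$ by (12). A message accounts for a single block, so it has $|\nu|\le2k$ and $|\mu|_\infty\le6$.

A reception therefore changes $a$ by at most $(8k+28)b$ before the carry. So $|z|\le8k+31\le b$. Between two receptions, a cell sends at most once and gains $z$, or gains $\sigma$ under the end rule. Thus $-b\le a\le2b$ throughout.

*The run is eventually $T$-periodic.* The input messages are $T$-periodic. So is the schedule, because $3^J\mid T$. Since $b^j\mid T$ for $j\le J$, all messages and sending times are $T$-periodic. Hence all the fields $d_j,\sigma_j,\tau_j$ are eventually $T$-periodic.

By (10) and (11), the sum of $\Pi_t+|v|^2-2v\cdot\xi_t$ over a period is
$$\frac{|S|^2-|X|^2}T=TN^2-T|H|^2-2H\cdot S\in\mathbb Z.$$
The payments are integers too. Let $\Delta a_j$ denote the change of $a_j$ over $T$ rounds. At all late instants, each $\Delta a_j$ is an integer, and (6) gives
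$$\sum_jb^{-j}\Delta a_j\in\mathbb Z.$$

We show by downward induction on $j$ that $\Delta a_j=0$ eventually. Suppose this holds for all indices larger than $j$. The displayed relation then gives $b\mid\Delta a_j$. Also, the amounts that cell $j$ gains on sending are eventually periodic. Now $a_j$ is a number in $[0,b)$, plus one such amount if the cell has sent since its last reception. So $|\Delta a_j|<b$, and therefore $\Delta a_j=0$.

Proposition 2(b) now gives an eventually $T$-periodic orbit $(e_t,x_t)$.

*The length.* Put $\mathcal L_t=\sum_{i<t}\ell_{e_i}$, and let $\Gamma_t$ be the debt before round $t$. By (6) and (8),
$$2N\mathcal L_t=2\Lambda^2\vartheta_t-2v\cdot X_t-(\Gamma_t-\Gamma_0).$$
Equivalently,
$$\mathcal L_t=N\vartheta_t+\frac{2v\cdot(\vartheta_tv-X_t)-(\Gamma_t-\Gamma_0)}{2N}.$$
The numerator is uniformly bounded and eventually periodic. So $\mathcal L_{t+T}=\mathcal L_t+NT$ for large $t$. Moreover, for large $N_0$, the points
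$$y_t=\mathcal L_t\,v/N-X_t$$
lie in $[-2,2]^4$ and are eventually $T$-periodic.

We have $y_{t+1}+\xi_t-y_t=\ell_{e_t}v/N$. Summing over a late period gives
$$\sum_tL_{e_t}(y_t,y_{t+1})=\frac\Lambda N\sum_t\ell_{e_t}=\Lambda T=|h|,\qquad\sum_th_{e_t}=\varphi(TH+S)=\varphi(h).$$
Property 3 of Proposition 1 provides the required closed curve. All the conditions imposed on $N_0$ depend only on $k$ and $b$. This proves Theorem A′, and with it Theorem A. ∎
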